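\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\NN{\mathcal N}\def\BB{\mathcal B}\def\TT{\mathcal T}\def\LL{\mathcal L}
\def\G{\Gamma}\def\D{\Delta}\def\wti{\widetilde}\def\ol{\overline}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ent}{ent}

\begin{document}
\title{Marked polytopes, $L^2$-Alexander torsion and stretch factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$-Alexander torsion is a real function which refines the marked polytope of a group. We show that for a hyperbolic 3--manifold it is eventually a monic monomial if and only if the cohomology class is fibered, and that it becomes one exactly at the square root of the dilatation. The same formula gives the stretch factor of every hyperbolic free-by-cyclic group. In particular the torsion determines the entropy function on a fibered cone.
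\end{abstract}
\maketitle

\section{Summary of results}

To a presentation $\pi=\langle x,y\,|\,r\rangle$ with $r$ cyclically reduced and with first Betti number two, Friedl and Tillmann \cite{FT} attach a marked polytope. Up to a segment it is the Newton polytope of the Fox derivative $r_y$, and its marked vertices determine the Bieri--Neumann--Strebel invariant $\Sigma$. They asked what else it knows, and how it relates to the invariants of \cite{DKL,AHR}, which compute the stretch factors of a free-by-cyclic group. The polytope is now known to be a group invariant \cite{FL17,HK}, to exist for all free-by-cyclic groups \cite{Ki1}, and to measure the complexity of their splittings \cite{JKS}. For 3--manifold groups it is dual to the Thurston norm ball \cite{FL17}.

A polytope is too coarse to record stretch factors. But a Laurent polynomial has a finer invariant than its Newton polytope, namely its Ronkin function, and this has a non-commutative version. Given $\xi\in H^1(G;\R)$, apply the automorphism $g\mapsto e^{\xi(g)}g$ of $\C[G]$ to the chain complex of the universal cover of a finite $K(G,1)$, and take the multiplicative $L^2$-torsion. The result is the \emph{$L^2$-Alexander torsion} $\tau(\xi)$ of Dubois, Friedl and L\"uck \cite{DFL}. For the groups considered below it is positive, and $\log\tau$ is well-defined up to adding a linear function \cite{Li17,Lu18}. For a presentation $\pi$ as above of a torsion-free group it is
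\[ \tau(\xi)=\det(r_y^{\,\xi})\big/\max\{1,e^{\xi(x)}\},\]
where $r_y^{\,\xi}$ is the twisted Fox derivative and $\det$ is the Fuglede--Kadison determinant.

For $\phi\in H^1(G;\Z)$ we write $\tau_\phi(t)=\tau(\log t\cdot\phi)$. The \emph{threshold} of $\phi$ is
\[ \kappa(\phi)=\inf\{\,t_0\geq 1\mid \text{there is a $k\in\R$ with $\tau_\phi(t)=t^k$ for all $t\geq t_0$}\,\}\in[1,\infty].\]
Our first main result computes it for hyperbolic 3--manifolds.

\begin{theorem}\label{thm1}
Let $M$ be an orientable hyperbolic 3--manifold of finite volume and let $\phi\in H^1(M;\Z)$ be primitive.
\begin{enumerate}
\item If $\phi$ is fibered and its monodromy has dilatation $\lambda$, then $\kappa(\phi)=\sqrt\lambda$.
\item If $\phi$ is not fibered, then $\kappa(\phi)=\infty$.
\end{enumerate}
\end{theorem}

For example, the threshold of the figure-eight knot is the golden ratio.

It was known that $\tau_\phi$ determines the volume, by its value at $t=1$ \cite{LS}, and the Thurston norm, by its degree \cite{Li17,FL19}. The theorem adds fiberedness and the dilatation. In the fibered case the inequality $\kappa(\phi)\leq\lambda$ was proved in \cite{DFL}, and the threshold was used as a knot invariant in \cite{BA}. To our knowledge its value was not known for any hyperbolic manifold. Regarding (2), the universal $L^2$-torsion, which takes values in a $K$-group, is known to detect fiberedness \cite{Du}. The leading coefficient of $\tau_\phi$ does not, since it equals one for many non-fibered hyperbolic knots \cite{BFH}.

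\begin{corollary}\label{cor}
Let $M\ne S^1\times D^2$ be a compact, orientable, irreducible 3--manifold with empty or toroidal boundary, and let $\phi\in H^1(M;\Z)$ be primitive. Then $\kappa(\phi)<\infty$ if and only if $\phi$ restricts to a fibered class on each hyperbolic JSJ piece. If $\phi$ is fibered with a fiber of negative Euler characteristic, then $2\log\kappa(\phi)$ is the topological entropy of the Nielsen--Thurston form of the monodromy.
\end{corollary}

The second main result is the group theoretic counterpart. The \emph{stretch factor} $\lambda(\Phi)$ of an automorphism $\Phi$ of a free group is the largest exponential growth rate of a conjugacy class under iteration.

\begin{theorem}\label{thm2}
Let $F$ be a finitely generated free group and suppose that
\[G=\langle F,s\mid sxs^{-1}=\Phi(x)\text{ for }x\in F\rangle\]
is a word-hyperbolic free-by-cyclic group. Let $\phi(F)=0$ and $\phi(s)=1$.
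\begin{enumerate}
\item We have $\kappa(\phi)=\sqrt{\lambda(\Phi)}$.
\item If $\Phi$ is fully irreducible, then a non-zero $\psi\in H^1(G;\Z)$ lies in $\Sigma(G)$ if and only if $\kappa(\psi)<\infty$.
\end{enumerate}
\end{theorem}

Clay \cite{Cl} earlier bounded the single value $\tau(0)$ from above in terms of stretch factors.

Now let $G$ be as in Theorem~\ref{thm1} or as in Theorem~\ref{thm2}(2). By a \emph{fibered cone} we mean a component of $\Sigma(G)$, viewed as a cone in $H^1(G;\R)$, which contains an integral class with finitely generated kernel. It is the cone of a marked vertex. The logarithms of the stretch factors extend to a continuous function $\ent$ on this cone which is homogeneous of degree $-1$ \cite{Fr2,Mc,DKL,AHR}. The torsion recovers this function.

\begin{theorem}\label{thm3}
On a fibered cone there is a linear function $\ell$ with $\log\tau\geq\ell$, and $\log\tau(\xi)=\ell(\xi)$ holds precisely when $\ent(\xi)\leq2$.
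\end{theorem}

Thus, when $G$ has two generators and one relator, the Fox derivative which gives the marked polytope also gives the stretch factors on each fibered cone. This supplies the relation asked for in \cite{FT}.

The square root appears because the $n$-th power of a train track Jacobian has about $\lambda^n$ distinct terms, hence $\ell^2$-norm about $\lambda^{n/2}$. This gives the upper bound on $\kappa$ quickly. For the lower bound one has to show that the $\ell^2$-growth takes place on a subspace whose von Neumann dimension does not shrink with $n$. For $R$-diagonal operators the corresponding fact is due to Haagerup and Larsen \cite{HL}, but a fibration offers no free independence. We create enough of it by passing to a face of the cone of closed orbits in a finite cover. The idea of using such faces to bound determinants is taken from Liu's work on Mahler measures \cite{Li20}. What is needed here is a face that contains a prescribed set of orbits, and this rests on virtual specialness \cite{Ag13,HaW}.

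In Section~\ref{sec:graphs} we state a theorem on weighted graphs from which everything follows. Its analytic half is in Section~\ref{sec:tree}, its geometric half is in Section~\ref{sec:faces}, and the two are combined in Section~\ref{sec:proofgraph}. The results above are deduced in Section~\ref{sec:main}. Section~\ref{sec:questions} lists some questions.

\subsection*{Convention}
We use the sign convention of \cite{FT} for $\Sigma(G)$. We write $\NN G$ for the group von Neumann algebra and $\Tr$ for the trace on $M_m(\NN G)$ with $\Tr 1=m$. The determinant is $\det T=\exp\Tr\log|T|$, which is zero if $T$ has a kernel. For $B\leq G$ we write $E_B$ for the conditional expectation onto $M_m(\NN B)$, which deletes the Fourier coefficients outside $B$.

\section{Graded graphs and their determinants}\label{sec:graphs}

\subsection{Determinants}
We use the following facts.
\begin{enumerate}
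\item[(D1)] The determinant is multiplicative, also over the blocks of a block triangular matrix. It is unchanged by induction, and restriction to a subgroup of index $d$ raises it to the power $d$ \cite{Lu02,DFL}.
\item[(D2)] If $T(z)$ is a polynomial in $z\in\C$, then $\log\det T(z)$ is subharmonic. Each $T\in M_m(\NN G)$ has a \emph{Brown measure} $\nu_T$ of mass $m$, characterized by $\log\det(z-T)=\int\log|z-w|\,d\nu_T(w)$ \cite{Br}.
\item[(D3)] The spectral distribution of $(T^nT^{*n})^{1/2n}$ converges weakly to the image of $\nu_T$ under $w\mapsto|w|$ \cite[Theorem 8.1]{HS}.
\end{enumerate}

\subsection{Graded graphs}
Let $\phi\colon G\to\Z$ be a non-zero homomorphism. A \emph{graded $G$-graph} is a directed graph $\D$ together with
\begin{enumerate}
\item a free $G$-action with finitely many orbits of vertices and arrows,
\item $G$-invariant weights $w(e)\in\C\setminus\{0\}$ on the arrows,
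\item an integer height function $h$ on the vertices which satisfies $h(gv)=h(v)+\phi(g)$ and increases by one along each arrow.
\end{enumerate}
Paths in $\D$ are always directed, and the weight of a path is the product of the weights of its arrows. A non-trivial path from $v$ to $gv$ is called a \emph{loop} at $v$ with \emph{label} $g$. We call $\D$ \emph{irreducible} if $\D/G$ is strongly connected, and \emph{unambiguous} if there is at most one path between any two vertices.

Pick representatives $v_1,\dots,v_m$ of the orbits of vertices. Let $T_{ij}=\sum w(e)g$, summed over the arrows $e$ from $v_i$ to a vertex $gv_j$. We put
\[ V(\D)=\log\det(1-T),\]
and we let $\mu(\D)$ be the spectral radius of the non-negative matrix obtained by replacing each term $w(e)g$ of $T$ by $|w(e)|^2$.

\begin{theorem}\label{thm:graph}
Suppose that either
\begin{enumerate}
\item[(a)] $G$ is torsion-free, word-hyperbolic and virtually compact special, or
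\item[(b)] $G$ is the fundamental group of an orientable cusped hyperbolic 3--manifold of finite volume and $\phi$ is a fibered class.
\end{enumerate}
Let $\D$ be an irreducible, unambiguous graded $G$-graph. Then $V(\D)>0$ if $\mu(\D)>1$, and $V(\D)=0$ otherwise.
\end{theorem}

The second assertion holds for every group.

\begin{lemma}\label{lem:upper}
For any graded $G$-graph we have $V(\D)=\int\log^+|z|\,d\nu_T(z)\geq0$. If $\D$ is unambiguous and $\mu(\D)\leq1$, then $V(\D)=0$.
\end{lemma}

\begin{proof}
For $|\zeta|=1$ the trace preserving automorphism $g\mapsto\zeta^{\phi(g)}g$ takes $T$ to a unitary conjugate of $\zeta T$. So $\nu_T$ is rotation invariant, and the formula follows from (D2) and Jensen's formula.

If $\D$ is unambiguous, then $\Tr(T^nT^{*n})$ is the sum of $|w|^2$ over the paths of length $n$ which start at $v_1,\dots,v_m$. For $\mu(\D)\leq1$ this grows at most polynomially. By Chebyshev's inequality and (D3), the measure $\nu_T$ is then supported on the closed unit disk.
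\end{proof}

\subsection{Faces}
Let $G_1\leq G$ have finite index, and let $\psi\colon G_1\to\Z$ be a homomorphism which is non-negative on all labels of loops that lie in $G_1$. Consider the union of the directed cycles of $\D/G_1$ on which $\psi$ vanishes. Take a component of this union, and a component $\D'$ of its preimage in $\D$. Then $\D'$ is an irreducible graded graph for its stabilizer $G'\leq G_1$. We call it a \emph{face} of $\D$.

\begin{lemma}\label{lem:face}
We have $\psi(G')=0$ and $[G:G_1]\cdot V(\D)\geq V(\D')$.
\end{lemma}

\begin{proof}
No cycle of the finite graph $\D/G_1$ is negative. Hence there is an integer function $k$ on the vertices of $\D$ which satisfies $k(gv)=k(v)+\psi(g)$ for $g\in G_1$ and does not decrease along arrows. It is constant on $\D'$, so $\psi(G')=0$.

Multiply the weight of each arrow from $v$ to $v'$ by $z^{k(v')-k(v)}$, and let $T(z)$ be the resulting matrix over $\C[G_1]$. For $|z|=1$ the automorphism $g\mapsto z^{\psi(g)}g$ shows that $\log\det(1-T(z))=[G:G_1]V(\D)$. By (D2) this number is at least $\log\det(1-T(0))$. The matrix $T(0)$ is block triangular, with diagonal blocks given by strongly connected components. One block is induced from $\D'$. The others contribute non-negatively by Lemma~\ref{lem:upper}.
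\end{proof}

\section{Expansion along a tree}\label{sec:tree}

A finitely generated group has \emph{rapid decay} if there is a polynomial $q$ such that $\|x\|\leq q(n)\|x\|_2$ for every group ring element $x$ supported in the ball of radius $n$. This property passes to finitely generated subgroups. It holds for the groups in Theorem~\ref{thm:graph} by \cite{dlH,DS}. The aim of this section is the following criterion.

\begin{proposition}\label{prop:tree}
Let $H$ be finitely presented with rapid decay. Let $\D$ be an irreducible, unambiguous graded $H$-graph with $\mu(\D)>1$. Suppose that the label $\gamma$ of some loop has the following property:
\begin{itemize}
\item[$(*)$] for each finitely generated $B\leq\ker\phi$ there is a $j\geq1$ with $B\cap\gamma^jB\gamma^{-j}=1$.
\end{itemize}
Then $V(\D)>0$.
\end{proposition}

\subsection{A ping-pong estimate}
The next lemma is a form of Powers' argument \cite{Po}.

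\begin{lemma}\label{lem:pp}
Consider an amalgam $\Lambda_1*_B\Lambda_2$. Let $P\in M_m(\NN\Lambda_1)$ be a projection and let $a\in M_m(\NN\Lambda_2)$. Then
\[ \|P(a-E_Ba)P\|\leq4\,\|a\|\,\|E_BP\|^{1/2}.\]
\end{lemma}

\begin{proof}
We work in $\ell^2(\Lambda_1*_B\Lambda_2)^m$. Let $Q$ be the projection onto the span of the group elements whose normal form begins with a letter of $\Lambda_2\setminus B$. Put $a'=a-E_Ba$. By the normal form theorem,
\[(1-Q)a'(1-Q)=0\quad\text{and}\quad QPQ=Q(E_BP)Q.\]
The second identity gives $\|PQ\|^2\leq\|E_BP\|$. The first gives $Pa'P=PQa'P+P(1-Q)a'QP$. Since $\|a'\|\leq2\|a\|$, the lemma follows.
\end{proof}

\subsection{The transfer operator}
From now on we assume the hypotheses of Proposition~\ref{prop:tree}. We may assume that the given loop starts at $v_1$ and that $h(v_1)=0$.

Suppose $\phi(H)=d\Z$. Keep only the vertices with height in $d\Z$, and take the paths of length $d$ as arrows. This preserves all hypotheses. The new matrix is a direct summand of $T^d$, so by (D3) and Lemma~\ref{lem:upper} it is enough to treat the new graph. After rescaling we can therefore assume that $\phi(t)=1$ for some $t\in H$ and that all $v_i$ have height zero. Then $T=St$, where $S$ is a matrix over $\C[K]$ and $K=\ker\phi$. We write $\mu=\mu(\D)$.

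As $H$ is finitely presented, there is a finitely generated $B\leq K$ which contains the support of $S$ and for which $H$ is the HNN-extension of $A=\langle B,tBt^{-1}\rangle$ over $B$ with stable letter $t$ \cite{BS}. Write $A_n$, $B_n$ and $S_n$ for the conjugates of $A$, $B$ and $S$ by $t^n$. For each $n$ we have
\begin{equation}\label{eq:amalgam}
K=K_{<n}*_{B_n}K_{\geq n},
\end{equation}
where $K_{<n}$ is generated by the $A_i$ with $i<n$, and $K_{\geq n}$ by those with $i\geq n$. Also $T^n=S_0\cdots S_{n-1}t^n$.

Let $\BB=M_m(\NN B)$ and define $\Theta\colon\BB\to\BB$ by $\Theta(x)=E_B(TxT^*)$. On $M_m(\NN K_{\geq1})$ the expectations onto $K_{<1}$ and onto $B_1$ agree. By induction this gives
\[\Theta^n(x)=E_B(T^nxT^{*n}).\]

\begin{lemma}\label{lem:LY}
There is a $\mu_1<\mu$ such that the following hold for all large $N$.
\begin{enumerate}
\item $\Theta^N$ is the sum of an operator of finite rank and an operator of norm at most $\mu_1^N$.
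\item There is a $C_N$ with $\|E_B(T^{*N}yT^N)\|\leq C_N\Tr y+2\mu_1^N\|y\|$ for all $y\geq0$ in $\BB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $j$ as in $(*)$. Call a path \emph{good} if it contains a translate of the $j$-th power of the given loop.

The group elements $g_1,\dots,g_N$ read along a path lie in $At$. So the edges $B,\,g_1B,\,\dots,\,g_1\cdots g_NB$ form a geodesic in the Bass--Serre tree. If the path is good, a subsegment of this geodesic has trivial stabilizer. Hence $g=g_1\cdots g_N$ satisfies $B\cap gBg^{-1}=1$. Consequently, for any $g'\in H$, at most one $b\in B$ satisfies $g^{-1}bg'\in B$, and at most one satisfies $gbg'^{-1}\in B$.

Write $T^N=U+U'$, where $U$ collects the good paths. Forbidding a path in a strongly connected graph strictly lowers the weighted growth rate, by Perron--Frobenius theory. Since $\D$ is unambiguous, $\|U'\|_2^2$ therefore grows at an exponential rate less than $\mu$. By rapid decay there is a $\mu_1<\mu$ with $\|U'\|^2\leq\mu_1^N$ for large $N$.

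By the previous paragraphs, $E_B(UxU^*)$, $E_B(UxU'^*)$ and $E_B(U'xU^*)$ depend on only finitely many Fourier coefficients of $x$. This gives (1). For $y\geq0$ we have
\[T^{*N}yT^N\leq2U^*yU+2U'^*yU'.\]
Again $E_B(U^*yU)$ depends on finitely many Fourier coefficients of $y$, and each of these is bounded by $\Tr y$. This gives (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tree}}
By Lemma~\ref{lem:LY}(1) the essential spectral radius of $\Theta$ is at most $\mu_1$. So we can pick $\sigma$ with $\max\{1,\mu_1\}<\sigma<\mu$ such that the circle of radius $\sigma$ misses the spectrum. The dual space splits into $\Theta^*$-invariant subspaces $\BB^*=E^u\oplus E^s$. In a suitable equivalent norm $|\cdot|$, the map $\Theta^*$ expands $E^u$ by a factor at least $\sigma_+>\sigma$, and has norm at most $\sigma_-<\sigma$ on $E^s$.

Let $f_*\in\BB^*$ send $x$ to the trace of its entry $x_{11}$. Then $f_*(\Theta^n(1))$ is the sum of $|w|^2$ over the paths of length $n$ from $v_1$. This is at least a constant times $\mu^n$. So $f_*$ has a non-zero component in $E^u$, and it lies in the interior of a cone
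\[\mathcal C=\{f\mid|f^s|\leq L|f^u|\}.\]
On $\mathcal C$ the quantities $\|f\|$ and $|f^u|$ are comparable. Hence there is a $c>0$ with the following property. For each $N$ there is a $\delta>0$ such that
\begin{equation}\label{eq:cone}
\begin{gathered}
f\in\mathcal C\ \text{ and }\ \|f'-\Theta^{*N}f\|\leq\delta\|f\|\\
\text{imply}\qquad f'\in\mathcal C,\quad |f'^u|\geq\sigma^N|f^u|,\quad\|f'\|\geq c\sigma^N\|f\|.
\end{gathered}
\end{equation}
Fix $N$ so large that Lemma~\ref{lem:LY} applies and $\beta:=c\sigma^N\geq4\mu_1^N$. Put $C=\max\{1,2C_N/\beta\}$.

We adjoin a free factor $\Z$ to $K$ and count it as part of each $K_{<n}$, so that \eqref{eq:amalgam} persists. Let $q\in\NN\Z$ be a projection of small trace $p>0$. Let $P_0$ be the matrix with entry $q$ in position $(1,1)$ and zeros elsewhere.

For a non-zero vector $\eta$ in the range of $P_0$ we put
\[ \eta_n=(S_0\cdots S_{n-1})^*\eta\quad\text{and}\quad f_n(x)=\langle t^nxt^{-n}\eta_n,\eta_n\rangle\ \text{ for }x\in\BB.\]
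The functional $f_n$ is positive, so $\|f_n\|=\|\eta_n\|^2$. Let $P_n$ be the projection onto the closure of the space of all $\eta_n$. Then $P_n\in M_m(\NN K_{<n})$ and $\Tr P_n\leq p$. We put $y_n=t^{-n}E_{B_n}(P_n)t^n\in\BB$.

\begin{claim}
If $p$ is small enough, then the following hold for all multiples $n\geq0$ of $N$ and all $\eta$:
\[ \|y_n\|\leq Cp,\qquad f_n\in\mathcal C,\qquad |f_n^u|\geq\sigma^n|f_0^u|.\]
\end{claim}

We have $\|y_0\|=p$. Lemma~\ref{lem:pp}, applied to the free product $\Z*K$, shows that $f_0/\|\eta\|^2$ is within $4\sqrt p$ of $f_*$. This settles the case $n=0$.

Assume the claim for $n$, and put $\Pi=S_n\cdots S_{n+N-1}\in M_m(\NN K_{\geq n})$. Then $\eta_{n+N}=\Pi^*\eta_n$, and so
\[ f_{n+N}(x)=\langle t^nT^NxT^{*N}t^{-n}\eta_n,\eta_n\rangle.\]
Since $P_n\eta_n=\eta_n$, Lemma~\ref{lem:pp} applied to \eqref{eq:amalgam} gives
\[ \|f_{n+N}-\Theta^{*N}f_n\|\leq4\|T^N\|^2\sqrt{Cp}\;\|f_n\|.\]
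We choose $p$ so that the factor on the right is at most $\delta$. This choice does not depend on $n$. By \eqref{eq:cone} the last two assertions hold for $n+N$, and moreover $\|\Pi^*\eta_n\|^2\geq\beta\|\eta_n\|^2$.

Thus $\Pi^*$ is bounded below by $\sqrt\beta$ on the range of $P_n$. It follows that $P_{n+N}\leq\beta^{-1}\Pi^*P_n\Pi$. We apply first the expectation onto $K_{\geq n}$, which takes $P_n$ to $E_{B_n}(P_n)$, and then the expectation onto $B_{n+N}$. We obtain $y_{n+N}\leq\beta^{-1}E_B(T^{*N}y_nT^N)$. Now Lemma~\ref{lem:LY}(2) gives
\[\|y_{n+N}\|\leq\beta^{-1}\big(C_N\,p+2\mu_1^N Cp\big)\leq Cp.\]
This proves the claim.

The claim shows that $P_0T^nT^{*n}P_0\geq c'\sigma^nP_0$ for a constant $c'>0$ and all multiples $n$ of $N$. The spectral projection of $T^nT^{*n}$ for $[0,c'\sigma^n)$ therefore meets $P_0$ trivially, so its trace is at most $m-p$. By (D3), $\nu_T$ gives mass at least $p$ to the set $\{|z|\geq\sqrt\sigma\}$. By Lemma~\ref{lem:upper} we conclude that $V(\D)\geq\frac p2\log\sigma>0$.\qed

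\section{Faces containing prescribed loops}\label{sec:faces}

\subsection{Special cube complexes}
In this section $X$ is a compact non-positively curved cube complex, and $\G=\pi_1(X)$ is word-hyperbolic. We assume that the hyperplanes of $X$ are two-sided and embedded, and that they neither inter-osculate nor self-osculate, directly or indirectly. Every compact special cube complex has a finite cover of this kind \cite{HW}. We use the following standard facts.
\begin{enumerate}
\item[(S1)] $\G$ is torsion-free and linear over $\Z$ \cite{HW}. Quasiconvex subgroups, and products of two such, are closed in the profinite topology \cite{HW,Mi}.
\item[(S2)] Each quasiconvex subgroup acts cocompactly on a convex subcomplex of $\wti X$ \cite{Ha1}. Each non-trivial element translates along a combinatorial geodesic line \cite{Ha2}.
\item[(S3)] Call two hyperplanes of $\wti X$ \emph{distant} if their distance exceeds a suitable constant. Then all geodesics joining two distant hyperplanes pass uniformly close to a common point, and the stabilizers of the two hyperplanes intersect trivially. There is a $k$ such that any $k$ distinct hyperplanes include a distant pair.
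\end{enumerate}
The first part of (S3) holds because hyperplanes are uniformly quasiconvex. For the last part, Helly's theorem for convex subcomplexes shows that hyperplanes which are pairwise close all meet one ball of bounded radius.

We also fix an epimorphism $G\to\G$, written $g\mapsto\bar g$, through which $\phi$ factors, and a graded $G$-graph $\D$.

\begin{lemma}\label{lem:tuples}
For each $R$ there is a finite index normal subgroup $\Lambda\leq\G$ with the following property. Let $(P_0,\dots,P_k)$ and $(Q_0,\dots,Q_k)$ be tuples of hyperplanes of $\wti X$, such that all members of each tuple meet one ball of radius $R$. Suppose that the $P_i$ are distinct and that $Q_i\in\Lambda P_i$ for all $i$. Then some $a\in\G$ satisfies $aQ_i=P_i$ for all $i$.
\end{lemma}

\begin{proof}
There are finitely many $\G$-orbits of such tuples. If the lemma fails, there are thus two tuples $(P_i)$ and $(Q_i)$ in different orbits, a cofinal chain $\Lambda_j$ of normal subgroups, and elements $g_j$ with $g_jQ_i\in\Lambda_jP_i$ for all $i$ and $j$. Write $Q_i=h_iP_i$, and let $K_i$ be the stabilizer of $P_i$. We denote closures in the profinite completion by a bar. A limit point $\hat g$ of the $g_j$ satisfies $\hat gh_i\in\ol{K_i}$ for all $i$.

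After renumbering, $P_0$ and $P_1$ are distant. We have $h_0^{-1}h_1\in\ol{K_0}\,\ol{K_1}\cap\G=K_0K_1$ by (S1). So there is an $a\in\G$ with $ah_0\in K_0$ and $ah_1\in K_1$. Then $x=\hat ga^{-1}$ lies in $\ol{K_0}\cap\ol{K_1}$.

Let $L=K_0\cap\Lambda_j$, and choose $b\in K_0$ with $x\in b\ol L$. Then $b\in\ol{K_1}\,\ol L\cap\G=K_1L$. Since $K_0\cap K_1=1$, this forces $b\in L$. Hence $x\in\ol{\Lambda_j}$ for all $j$, and so $x=1$. It follows that $ah_i\in\ol{K_i}\cap\G=K_i$ for all $i$. Thus $aQ_i=P_i$ for all $i$, which is a contradiction.
\end{proof}

\subsection{Retractions which do not speed up loops}

\begin{proposition}\label{prop:retract}
Let $H\leq\G$ be quasiconvex. There are a finite index subgroup $\G_1\leq\G$ and a homomorphism $r\colon\G_1\to H$ which is the identity on a finite index subgroup of $H$, such that the following holds. If $g$ is the label of a loop in $\D$ and $\bar g\in\G_1$, then either $r(\bar g)$ is conjugate to $\bar g$ in $\G$, or $\phi(r(\bar g))<\phi(\bar g)$.
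\end{proposition}

\begin{proof}
Let $\wti Y\subset\wti X$ be a convex subcomplex on which $H$ acts cocompactly. We fix a large number $L$, to be specified below, and take $\Lambda$ from Lemma~\ref{lem:tuples} with $R=k(L+1)+1$.

We use the canonical retraction of Haglund and Wise \cite{HW} for the local isometry from $Y'=\wti Y/(H\cap\Lambda)$ to $X'=\wti X/\Lambda$. Let us recall it. An edge path in $X'$ and a starting vertex in $Y'$ determine a \emph{shadow} path in $Y'$. Whenever the path crosses a hyperplane $P$ of $X'$, the shadow crosses the edge at its current vertex which maps to an edge dual to $P$. If there is no such edge, it stays where it is. The edge is unique since $P$ does not self-osculate. Homotopic paths have homotopic shadows since there is no inter-osculation.

Fix a base vertex in $Y'$. Let $\G_1\leq\Lambda$ consist of the closed paths whose shadow is closed, and let $r$ send a path to its shadow. Then $\G_1$ has finite index and $r$ is the identity on $H\cap\Lambda$. Lifting shadows gives an $r$-equivariant map from the vertices of $\wti X$ to those of $\wti Y$. It either collapses an edge dual to a hyperplane $P$, or sends it to an edge dual to a hyperplane in $\Lambda P$.

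Extend $\phi$ to an equivariant function on the vertices of $\wti X$. For a path $\alpha$ we write $\phi(\alpha)$ for the increment of this function. Map the vertices of $\D$ equivariantly to $\wti X$. Paths in $\D$ then become uniform quasigeodesics, because $\phi$ increases along them at unit rate up to a bounded error.

Now let $g$ be as in the statement, and let $\alpha$ be a combinatorial axis of $\bar g$. By the Morse lemma, $\alpha$ is uniformly close to the periodic path in $\D$. So there is a constant $C_0$, independent of $g$ and $L$, such that
\begin{equation}\label{eq:linear}
\phi(\alpha')\geq\operatorname{length}(\alpha')/C_0-C_0\quad\text{for every subpath $\alpha'$ of $\alpha$.}
\end{equation}
Let $\beta$ be the image of $\alpha$ in $\wti Y$. If $\beta$ is constant, then $r(\bar g)=1$ and we are done. Otherwise let $(e_i)_{i\in\Z}$ be the edges of $\alpha$ which are not collapsed, in their natural order. Let $P_i$ be the hyperplane dual to $e_i$, and let $Q_i\in\Lambda P_i$ be dual to the corresponding edge of $\beta$. The $P_i$ are distinct. A subpath of $\alpha$ between $e_i$ and $e_{i+1}$ is called a \emph{gap} if it is longer than $L$. The gaps cut the index set into \emph{runs}.

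Lemma~\ref{lem:tuples} applies to any $k+1$ consecutive indices of a run. Two successive such windows share $k$ hyperplanes, and among them is a distant pair. So by (S3) they give the same element of $\G$. Thus for each run with more than $k$ indices there is one $a\in\G$ with $aQ_i=P_i$ throughout the run.

First suppose that there is no gap. For some $n$ we have $P_{i+n}=\bar gP_i$ and $Q_{i+n}=r(\bar g)Q_i$ for all $i$. So $ar(\bar g)a^{-1}$ and $\bar g$ agree on all the $P_i$. By (S3) they are equal.

Now suppose that there is a gap. By periodicity all runs are then finite.

\begin{claim}
There is a $C_1$, independent of $g$ and $L$, such that the subpaths $\alpha'$ and $\beta'$ belonging to a run satisfy $\phi(\beta')\leq\phi(\alpha')+C_1$.
\end{claim}

If the run has at most $2k$ indices, then $\beta'$ has bounded length, and the claim follows from \eqref{eq:linear}. Otherwise $a\beta'$ crosses each hyperplane $P_i$ of the run once and crosses nothing else, so it is a geodesic. Its first $k$ edges cross a distant pair, which $\alpha'$ also crosses. By (S3) the initial point of $a\beta'$ is uniformly close to a point of $\alpha'$ between these two crossings. Likewise its terminal point is uniformly close to a later point of $\alpha'$. So up to a bounded error, $\phi(\beta')=\phi(a\beta')$ is the increment along a subpath of $\alpha'$. Together with \eqref{eq:linear} this proves the claim.

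We choose $L$ so that $L/C_0-C_0>C_1$. Then $\phi$ increases by more than $C_1$ along each gap, while $\beta$ does not move. A period of $\alpha$ consists of equally many runs and gaps. Summing over a period gives $\phi(r(\bar g))<\phi(\bar g)$.
\end{proof}

\subsection{A quasiconvex subgroup with many loops}

\begin{proposition}\label{prop:loops}
Suppose that $\D$ is irreducible, that $\mu(\D)>1$, and that the labels of the loops at a vertex $v$ generate a non-elementary subgroup of $\G$. Then there are
\begin{enumerate}
\item a set $\LL$ of loops at $v$, all of the same length, with $\sum_{c\in\LL}|w(c)|^2>1$,
\item a subgroup $H_0\leq\G$ which contains the images of their labels, and
\item a further loop at $v$ whose label has image $u\in\G$,
\end{enumerate}
such that $\langle H_0,u\rangle$ is quasiconvex and is the free product $H_0*\langle u\rangle$.
\end{proposition}

\begin{proof}
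Let $\G_0\leq\G$ be generated by the labels of the loops at $v$. Each hyperplane of $X$ gives an action of $\G$ on a tree, and $\wti X$ embeds in the product of these trees. So some element of $\G_0$ is hyperbolic on one of them, say $\TT$. By (S3) long segments of $\TT$ have trivial stabilizers. Since $\G_0$ is non-elementary, it therefore contains a free group $F_2$ of rank two which acts freely on $\TT$.

This $F_2$ is quasiconvex, and so are the vertex and edge stabilizers. By (S1) there is a finite index subgroup $\G'\supset F_2$ such that the finite core of $\TT/F_2$ embeds in $\TT/\G'$. From now on we consider only loops at $v$ whose labels map to $\G'$. They generate $\G_0\cap\G'$, because the first homotopy group of a strongly connected graph is generated by directed cycles. So their classes span a subspace of $H_1(\TT/\G';\Q)$ of dimension at least two.

For infinitely many $n$, the sum of $|w|^2$ over these loops of length $n$ is at least a constant times $\mu(\D)^n$. The loops of length $n$ represent only polynomially many classes in $H_1(\TT/\G';\Z)$. So for some $n$, those in a single class form a set $\LL$ as in (1).

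Choose $\chi\in H^1(\TT/\G';\Z)$ which vanishes on this class but not on some loop $u_0$. The labels of $\LL$ lie in a subgroup $H_0\leq\ker\chi$ given by a finite connected subgraph of the graph of groups $\TT/\ker\chi$. This subgroup acts cocompactly on the convex subcomplex of $\wti X$ lying over a subtree, so it is quasiconvex. No non-trivial power of $u_0$ lies in $H_0$. By the ping-pong theorem for quasiconvex subgroups \cite{Gi}, a high power $u$ of $u_0$ has the required property.
\end{proof}

\section{The proof of Theorem~\ref{thm:graph}}\label{sec:proofgraph}

By Lemma~\ref{lem:upper} we may assume that $\mu(\D)>1$. If $\D/G$ is a single cycle, then $V(\D)$ is the logarithm of the absolute value of its weight, which is positive. Otherwise there are two distinct loops of equal length at some vertex $v$. As $\D$ is unambiguous, their labels generate a free semigroup, and hence a non-elementary group.

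We are free to pass to a finite index subgroup of $G$ and to the part of $\D$ lying over one component of the new quotient. In case (a) we can therefore assume that $G=\G$ is as in Section~\ref{sec:faces}.

In case (b) we fill each cusp along a high multiple of the slope killed by $\phi$. By Thurston's Dehn filling theorem the result is a closed hyperbolic orbifold, and any given non-trivial element survives if the multiple is high enough. We apply this to an element of the second derived subgroup of our non-elementary group. Its image then remains non-elementary, as infinite elementary subgroups of the orbifold group are metabelian. The orbifold group is virtually compact special \cite{Ag13,AFW}. So after passing to a finite index subgroup we again have a map $G\to\G$ as in Section~\ref{sec:faces}.

Take $\LL$, $H_0$ and $u$ from Proposition~\ref{prop:loops}, and apply Proposition~\ref{prop:retract} to $H=H_0*\langle u\rangle$. Let $G_1\leq G$ be the preimage of $\G_1$. Then
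\[ \psi(g)=\phi(g)-\phi(r(\bar g))\]
is a homomorphism $G_1\to\Z$ which is non-negative on labels of loops.

Any concatenation of loops from $\LL$ and of the loop $u$ has a power on which $r$ is the identity, and hence on which $\psi$ vanishes. So the face $\D'$ through $v$ contains all these concatenations. In particular $\mu(\D')>1$. Let $G'$ be the stabilizer of $\D'$ and let $\ol{G'}$ be its image in $\G$. The latter is non-elementary, since it contains non-trivial elements of both free factors of $H$. By Lemma~\ref{lem:face} it suffices to show that $V(\D')>0$.

\begin{claim}
The map $r$ is injective on $\ol{G'}$.
\end{claim}

The labels of the loops of $\D'$ at $v$ form a semigroup which generates $G'$. For each such label $g$ we have $\psi(g)=0$, so $r(\bar g)$ is conjugate to $\bar g$. Choose a faithful linear representation of $\G$. Then $\bar g$ and $r(\bar g)$ have the same trace on this semigroup. The Zariski closure of a semigroup of invertible matrices is a group. Applied to the pairs $(\bar g,r(\bar g))$, this shows that the traces agree on all of $\ol{G'}$.

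So the kernel of $r$ in $\ol{G'}$ consists of unipotent matrices, and it is nilpotent by Kolchin's theorem. A non-elementary subgroup of a torsion-free hyperbolic group has no non-trivial nilpotent normal subgroup. This proves the claim.

In case (a), the map $r$ embeds $G'$ in $H$, and it preserves $\phi$ because $\psi(G')=0$. We use it to induce $\D'$ to a graded $H$-graph, which changes neither $V$ nor $\mu$. The group $H$ is hyperbolic, and a positive power of $u$ is the label of a loop. By Proposition~\ref{prop:tree} it remains to check $(*)$.

So let $B\leq H\cap\ker\phi$ be finitely generated. It acts cocompactly on a subtree $\TT_B$ of the Bass--Serre tree of $H=H_0*\langle u\rangle$, in which edge stabilizers are trivial. If $\TT_B$ contained a ray in the axis of $u$, then a non-trivial power of $u$ would lie in $B$. This is impossible as $\phi(u)>0$. So $\TT_B$ projects to a bounded part of the axis. For large $j$ the trees $\TT_B$ and $u^j\TT_B$ are then disjoint. The group $B\cap u^jBu^{-j}$ fixes the segment between them and is thus trivial.

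In case (b) we apply Proposition~\ref{prop:tree} to $G'$ itself, which is finitely presented by Scott's core theorem. The group $\G$ is one-ended, so the free product $H$ has infinite index. Hence $r$ has infinite kernel, and by the claim $G'$ has infinite index in $G$. Since $\phi(G')\neq0$, each finitely generated $B\leq G'\cap\ker\phi$ has infinite index in the fiber group. It is therefore geometrically finite \cite{SS}.

The labels of the loops of $\D'$ at $v$ form a semigroup which generates a non-elementary Kleinian group, so one of them, $\gamma$, is loxodromic. No non-trivial power of $\gamma$ lies in $B$, so its fixed points lie outside the limit set of $B$. For large $j$ the limit sets of $B$ and $\gamma^jB\gamma^{-j}$ are then disjoint. This gives $(*)$ and completes the proof.\qed

\section{The proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec:main}

\subsection{The torsion of a mapping torus}
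Let $G$ be the group of a fibered hyperbolic 3--manifold or a hyperbolic free-by-cyclic group. Let $\phi$ be a primitive class with finitely generated kernel, and let $\lambda$ be the dilatation or stretch factor of its monodromy. Then $G$ satisfies (a) or (b) of Theorem~\ref{thm:graph}, by \cite{Ag13,AFW,HaW}.

We represent the monodromy by a cellular map $f\colon Y\to Y$ as follows.
\begin{enumerate}
\item For a free group, $f$ is a relative train track map \cite{BH92}.
\item For a surface, $Y$ is an invariant train track for the pseudo-Anosov map \cite{BH95}, together with a 2--cell for each complementary disk.
\end{enumerate}
Let $T_i$ be the matrix over $\Z[G]$ which describes $f$ on the $i$-chains of the universal cover, multiplied by the inverse of the stable letter. All its terms have $\phi$-value $-1$. For a rose, $T_1$ is $s^{-1}$ times the Fox Jacobian of $\Phi$. The chain complex of the mapping torus is the cone of $1-T_*$. So up to a linear function we have
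\[\log\tau(\xi)=\log\det(1-T_1^\xi)-\log\det(1-T_0^\xi)-\log\det(1-T_2^\xi),\]
compare \cite{DFL}.

The matrix $T_1$ is block triangular. Its diagonal blocks belong to the irreducible blocks and the zero blocks of the transition matrix of $f$.

An exponentially growing block is the matrix of an irreducible graded $G$-graph $\D_i$ for $-\phi$, with weights $\pm1$. The vertices of $\D_i$ are the lifts of the edges in that block, and the paths of length $n$ from $e$ to $e'$ are the occurrences of $e'$ in the lift of $f^n(e)$. This graph is unambiguous. Indeed, for a relative train track map no edge of the stratum cancels when $f^n(e)$ is tightened, and on a surface train paths lift to embedded paths in the universal cover. The largest of the numbers $\mu(\D_i)$ is $\lambda$. For a pseudo-Anosov map there is just one such block, and the same holds for an irreducible automorphism if we take $f$ to be a train track map.

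The remaining diagonal blocks of $T_1$, and the matrices $T_0$ and $T_2$, have at most one term $\pm g$ in each row. Their determinants are products of factors $\max\{1,e^{-\xi(z)}\}$, one for each periodic orbit of cells. Here $z$ is the class of a closed orbit of the suspension flow or semiflow, oriented so that $\phi(z)>0$.

Write $\D_i^\xi$ for the graph in which each term $g$ has been multiplied by $e^{\xi(g)}$. We conclude that there is a linear function $\ell$ such that
\begin{equation}\label{eq:torsion}
\log\tau(\xi)=\ell(\xi)+\sum_iV(\D_i^\xi)\quad\text{whenever $\xi\geq0$ on all closed orbits.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}(1) and Theorem~\ref{thm2}(1)]
Take $\xi=\log t\cdot\phi$ with $t\geq1$. Then $\mu(\D_i^\xi)=\mu(\D_i)/t^2$. By Theorem~\ref{thm:graph} the sum in \eqref{eq:torsion} is zero for $t\geq\sqrt\lambda$ and positive for $1\leq t<\sqrt\lambda$.
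\end{proof}

\subsection{Fibered cones}
Now assume that the monodromy is pseudo-Anosov or fully irreducible, so that there is one graph $\D$. Its quotient is not a single cycle, as $\lambda>1$. Let $\mathcal F$ be the fibered cone containing $\phi$. We recall two facts, which are due to Fried \cite{Fr1,Fr2} for 3--manifolds (see also \cite{Mc}), and to \cite{DKL,AHR} for free-by-cyclic groups.
\begin{enumerate}
\item A class $\xi$ lies in $\mathcal F$ if and only if it is positive on all closed orbits. Equivalently, it is negative on the labels of all loops of $\D$.
\item For $\xi\in\mathcal F$, the number $\ent(\xi)$ is the unique $h$ for which the matrix obtained from that of $\D$ by replacing each term $\pm g$ by $e^{h\xi(g)}$ has spectral radius one.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The spectral radius in (2) is strictly decreasing in $h$, and for $h=2$ it equals $\mu(\D^\xi)$. So $\mu(\D^\xi)\leq1$ if and only if $\ent(\xi)\leq2$. Now apply Theorem~\ref{thm:graph} and \eqref{eq:torsion}.
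\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(2) and Theorem~\ref{thm2}(2)]
Let $\psi$ be an integral class. Passing to a finite index subgroup multiplies $\log\tau$ by the index, and it does not change whether $\psi$ is fibered or lies in $\Sigma$. After doing so, we may assume that $\psi$ lies in the closure of a fibered cone $\mathcal F$. For 3--manifolds this is Agol's virtual fibering theorem \cite{Ag08,AFW}. For free-by-cyclic groups it follows from \cite[Theorem 5.2]{Ki2}, since $\Sigma$ has finitely many components \cite{Ki1}. In the latter case the new monodromy is again irreducible, because for hyperbolic mapping tori irreducibility is a commensurability invariant \cite{Mu}.

By \eqref{eq:torsion} we have
\begin{equation}\label{eq:ray}
\log\tau(u\psi)=u\,\ell(\psi)+v(u)\quad\text{for $u\geq0$,}
\end{equation}
where $v(u)=V(\D^{u\psi})\geq0$. The class $\psi$ is non-positive on all labels of loops. So after conjugating by a diagonal matrix, all weights of $\D^{u\psi}$ have absolute value at most one. Hence $v$ is bounded. It follows that $\kappa(\psi)<\infty$ if and only if $v(u)=0$ for all large $u$.

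If $\psi\in\mathcal F$, then $\mu(\D^{u\psi})$ tends to zero, and so $\kappa(\psi)<\infty$.

Otherwise $\psi$ lies on the boundary of $\mathcal F$. Then it is not fibered and it does not lie in $\Sigma$. Some simple cycle of $\D/G$ has weight $\pm1$ for all $u$. This cycle is a proper subgraph of a strongly connected graph, so $\mu(\D^{u\psi})>1$. By Theorem~\ref{thm:graph} we have $v(u)>0$ for all $u$. Thus $\kappa(\psi)=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The torsion is the product of the torsions of the JSJ pieces, and a piece that is not hyperbolic contributes a power of $\max\{1,t\}$ \cite{DFL}. Each hyperbolic piece contributes a term of the form \eqref{eq:ray} with $v$ bounded and non-negative. This includes pieces on which the class vanishes, where $v$ is a positive constant. So $\kappa(\phi)$ is the largest of the thresholds of the hyperbolic pieces, or $1$ if there are none.

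If $\phi$ restricts to $d$ times a primitive fibered class with dilatation $\lambda$, then the piece has threshold $\lambda^{1/2d}$. The monodromy permutes $d$ subsurfaces in this piece, and its entropy there is $\frac1d\log\lambda$. The corollary follows.
\end{proof}

\section{Conclusion and questions}\label{sec:questions}

For hyperbolic 3--manifolds, and for hyperbolic free-by-cyclic groups with fully irreducible monodromy, the $L^2$-Alexander torsion determines both the marking of the polytope and the entropy on each fibered cone. For groups we needed hyperbolicity only to construct faces and to have rapid decay, but we do not know how to do without it.

\begin{question}
Does $\kappa(\phi)=\sqrt{\lambda(\Phi)}$ hold for all free-by-cyclic groups, and for all ascending HNN-extensions of finitely generated free groups?
\end{question}

The index in Lemma~\ref{lem:face} comes from a compactness argument, so we get no useful estimate for the size of $\log\tau-\ell$.

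\begin{question}
At what rate does $\log\tau-\ell$ vanish as $\ent(\xi)$ decreases to $2$?
\end{question}

The Ronkin function of a Laurent polynomial can also be affine on bounded open sets, which belong to lattice points in the interior of the Newton polytope.

\begin{question}
For a hyperbolic 3--manifold, is every open set on which $\log\tau$ is affine contained in one of the regions described in Theorem~\ref{thm3}?
\end{question}

\end{document}
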